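# Cumulative merging and Pirogov–Sinai theory for long-range interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the low temperature phase diagram of lattice spin systems with power law interactions and finitely many ground states satisfying a Peierls condition. No symmetry or correlation inequality is assumed. The result holds for every summable decay exponent $s>d$ when $d\ge2$, and for $1<s\le2$ when $d=1$. It gives the Gibbs phase rule, all periodic Gibbs measures, and the decay of correlations. To the best of our knowledge, this was previously available only for $s>3d+1$.

The proof groups defects by cumulative merging. After merging, every configuration inside a contour is close to a ground state. This lets us replace the usual induction and cluster expansion by a variational principle.

**Contents.** 1. Introduction. 2. Cumulative merging of defects. 3. Free energies and the Peierls estimate. 4. Connection with the phase diagram. 5. Questions and possible extensions.

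## 1. Introduction

Pirogov–Sinai theory describes the coexistence of phases that are not related by a symmetry. Consider a finite range spin system with $m$ ground states, in which an interface costs an energy proportional to its area, and add $m-1$ external fields. Pirogov and Sinai [PS] proved that the phase diagram at low temperature is a small deformation of the one at zero temperature. Zahradník [Z] proved that there are no other periodic Gibbs measures.

Many physical interactions decay like a power $|x-y|^{-s}$, and the model makes sense as soon as $s>d$. Park [Pa] extended the theory to pair interactions with $s>3d+1$. We know of no better general result. Even for van der Waals forces in three dimensions, where $s=6$, it does not apply. The extension to slower decay is a long-standing problem; see [EFS, Appendix B] and [ABEH]. The purpose of this paper is to solve it.

Much more is known in the presence of a symmetry. For the Ising ferromagnet, contour arguments go back to [GGR] for $s>d+1$, and to [FS, CFMP] in dimension one. Affonso, Bissacot, Endo and Handa [ABEH] reached all $s>d$ for $d\ge2$. Their method was extended to random fields [ABM] and to Potts and clock models [ABFW]. These arguments erase a contour by applying a symmetry to the spins inside it. There is also an obstruction: for $d<s\le d+1$, an arbitrarily weak antiferromagnetic tail destroys the spontaneous magnetisation of the Ising model at all temperatures [BCK]. The Peierls condition must therefore take the tail into account.

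Let us define the model. Write $|\cdot|$ for the sup norm on $\mathbb Z^d$. Let $S$ be a finite set of spins and $Q=\{1,\dots,m\}\subset S$. The formal Hamiltonian is

$$\sum_{X}\Phi_X(\sigma)+\sum_x\big(e(\sigma_x)-h(\sigma_x)\big).$$

The interaction $\Phi$ is translation invariant and indexed by finite sets $X$ with $|X|\ge2$. The term $\Phi_X$ depends on the spins in $X$ and vanishes when they are all equal. The function $e:S\to\mathbb R$ vanishes on $Q$. The field $h$ vanishes outside $Q$ and at $m$. We write $h_q=h(q)$, and $\mathcal H\simeq\mathbb R^{m-1}$ for the space of fields.

Any absolutely summable interaction can be put in this *normal form*. Subtract from $\Phi_X(\sigma)$ the average over $x\in X$ of its value on the constant configuration $\sigma_x$, move this average to the on-site term, and add a constant.

The decay is measured by a kernel

$$J(u)=|u|^{-s}+J_1(u)\quad(u\ne0),\qquad J(0)=0,$$

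where $J_1\ge0$ is even and $\sum_u|u|J_1(u)<\infty$. Put $\|J\|=\sum_uJ(u)$. A *$q$-configuration*, for $q\in Q$, is a configuration equal to $q$ outside a finite set. For such a configuration let

$$U(\sigma)=\sum_X\Phi_X(\sigma),\qquad \mathcal E(\sigma)=\sum_{x,y}J(x-y)\mathbf 1_{\{\sigma_x\ne\sigma_y\}}+|\{x:\sigma_x\notin Q\}|.$$

We assume that, for some $K\ge1$:

- **(A1)** $\sum_{X\ni x,y}\|\Phi_X\|_\infty\le KJ(x-y)$ for all $x\ne y$.
- **(A2)** $U(\sigma)+\sum_xe(\sigma_x)\ge\mathcal E(\sigma)/K$ for every $q\in Q$ and every $q$-configuration $\sigma$.

When $s>d+1$, (A2) is the usual Peierls condition.

*Heuristic.* The classical theory erases a contour and compares the partition functions of its interior in two different phases. Two things make this hard. The interior interacts with the exterior. Moreover, if the interior phase is unstable, it may be filled by a droplet of another phase, so nothing is known beforehand about its typical configurations.

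Now merge two groups of defects whenever their distance is at most a power of the smaller of their weights, add the weights, and repeat. This is the cumulative merging that Ménard and Singh [MS] introduced for the contact process. A droplet that fills much of a contour is absorbed into it. The contours that remain inside are tiny compared with their distance to the boundary and to each other. So *every* interior configuration is dilute, whether or not its phase is stable. A dilute configuration interacts weakly with the exterior. It can also be implanted in an infinite dilute state, which bounds its partition function by a constrained free energy. Since the weights cumulate, the merging costs only an exponential factor in the number of contours.

Section 2 carries out this construction, Section 3 derives a Peierls estimate, and Section 4 proves the following theorem. We write $\mu^q_\Lambda$ for the Gibbs measure in a box $\Lambda$ with boundary condition $q$, at inverse temperature $\beta$.

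**Theorem 1.1.** *Let $d\ge2$ and $s>d$, or $d=1$ and $1<s\le2$. Assume (A1) and (A2). There are $\beta_0,c>0$, depending only on $d,|S|,J,K$, such that for each $\beta\ge\beta_0$ there is a bi-Lipschitz homeomorphism $\Theta$ of $\mathcal H$ with the following properties. For $h\in\mathcal H$, let $Q(h)$ be the set of $q\in Q$ that maximise $\Theta_q(h)$.*

1. *For $q\in Q(h)$, the measures $\mu^q_\Lambda$ converge as $\Lambda\uparrow\mathbb Z^d$ to a translation invariant extremal Gibbs measure $\mu^q$. Moreover $\mu^q(\sigma_0\ne q)\le e^{-c\beta}$ and $h_q\ge\max h-e^{-c\beta}$.*
2. *Every periodic Gibbs measure is a convex combination of the $\mu^q$, $q\in Q(h)$.*
3. *There is a summable function $G$ such that, for $q\in Q(h)$ and for $f,g$ depending on the spins in finite sets $A,B$,*
$$|\mathrm{Cov}_{\mu^q}(f,g)|\le2\|f\|_\infty\|g\|_\infty\sum_{x\in A,\,y\in B}G(x-y).$$
*If $J_1=0$, then $G(u)\le(1+|u|)^{-s}$.*

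In particular, all $m$ phases coexist at exactly one field. Any given $k$ of them, and no others, coexist on a Lipschitz manifold of codimension $k-1$.

**Corollary 1.2.** *The conclusions of Theorem 1.1 hold for the following models.*

1. *For $d\ge2$: a finite range model with constant ground states $Q$ satisfying the usual Peierls condition, perturbed by any translation invariant interaction $\Psi$ with $\sum_{X\ni0}|X|(1+\mathrm{diam}\,X)\|\Psi_X\|_\infty$ small enough.*
2. *For $d,s$ as in the theorem: $\Phi_{\{x,y\}}=|x-y|^{-s}\varphi(\sigma_x,\sigma_y)$, where $\varphi\ge0$ is symmetric, vanishes on the diagonal and is positive on pairs of distinct elements of $Q$, and $e>0$ outside $Q$.*

The first case includes small pair perturbations of either sign with $s>d+1$, a threshold that is optimal by [BCK]. The second gives, for instance, the triple point of the long-range Blume–Capel model.

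Several ingredients are borrowed. Separating contours by a power of the smaller size goes back to Fröhlich and Spencer [FS], whose construction we use when $d=1$. Partitions close to those of [MS], and bounds on the interaction between contours of the kind in Lemma 2.5, appear in [ABEH, ABM, ABFW]. Restricted ensembles were used in Pirogov–Sinai theory in [BKL]. The new step is to combine the dilution produced by merging with a constrained variational principle (Proposition 3.1).

## 2. Cumulative merging of defects

Two sites are neighbours if $|x-y|=1$, and connectedness refers to this graph. We write $B(A,l)$ for the set of sites within distance $l$ of $A$, and

$$J(A,A')=\sum_{x\in A,\,y\in A'}J(x-y),\qquad F(A)=J(A,A^c).$$

We fix

$$C_0=|S|(1+\|J\|),\qquad\delta=\frac1{60K^2C_0}.$$

A constant $M\ge16$ will be chosen large in Section 2.3, depending only on $d,J,\delta$.

### 2.1 Definition and general properties

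A site $x$ is a *defect* of $\sigma$ unless $\sigma$ is constant on $B(x,1)$ with value in $Q$. Let $D(\sigma)$ be the set of defects. If a connected set $A$ contains no defect, then $\sigma$ is constant on $B(A,1)$. Since $J\ge1$ on neighbours,

$$|D(\sigma)|\le\mathcal E(\sigma).\tag{2.1}$$

Let $d\ge2$ and let $D$ be a finite set. Start from its singletons, and merge two classes $C,C'$ whenever

$$\mathrm{dist}(C,C')\le M\min(|C|,|C'|)^3.$$

Continue until no such pair remains. This is the procedure of [MS] with weights $M^{1/3}\mathbf 1_D$ and expansion exponent $3$. By [MS, Propositions 2.4 and 2.6], the outcome does not depend on the order of the merges, and each resulting *cluster* $C$ satisfies

$$\mathrm{diam}\,C\le\tfrac16M|C|^3,\qquad B(C,M|C|^3)\text{ is connected}.\tag{2.2}$$

When $d=1$, a group of defects may have different spins on its two sides, and must then keep merging. Call an interval $I$ *erasable* for $\sigma$ if its endpoints are defects, the set $B(I,M|I|^{3/2})\setminus I$ contains no defect, and $\sigma$ is constant on that set. For a $q$-configuration with defects, the convex hull of $D(\sigma)$ is always erasable.

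**Definition 2.1.** A *contour of type $q$* is a $q$-configuration $\gamma$ with $D(\gamma)\ne\emptyset$ such that:

- if $d\ge2$, the set $D(\gamma)$ is a single cluster; we put $v(\gamma)=|D(\gamma)|^2$;
- if $d=1$, the convex hull $I$ of $D(\gamma)$ is the only erasable interval; we put $v(\gamma)=|I|$.

Its *influence radius*, *halo* and *body* are

$$\rho(\gamma)=Mv(\gamma)^{3/2},\qquad O(\gamma)=B(D(\gamma),\rho(\gamma)),\qquad V(\gamma)=\{x:\gamma_x\ne q\}.$$

**Lemma 2.2.** *The halo is connected. Each site of $V(\gamma)$ is a defect or lies on a line between two sites of $V(\gamma)\cap D(\gamma)$. Moreover,*

$$|V(\gamma)|\le v(\gamma),\qquad V(\gamma)\subset B(D(\gamma),v(\gamma)),\qquad\mathrm{diam}\,V(\gamma)\le\rho(\gamma).$$

*Proof.* The halo is connected by (2.2) if $d\ge2$, and it is an interval if $d=1$.

Let $x\in V(\gamma)$ not be a defect. Each axis half-line from $x$ contains a defect, since $\gamma=q$ at infinity. The spin is constant along it up to and including the first defect. This proves the second claim, and shows that $V(\gamma)$ lies in the bounding box of $D(\gamma)$. The diameter bound follows.

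If $d\ge2$, a site of $V(\gamma)$ is determined by one defect on each of its first two axis lines, so $|V(\gamma)|\le|D(\gamma)|^2$. If $d=1$, the volume bound is clear. Finally, the segment from $x$ to the first defect lies in $V(\gamma)$, so its length is at most $v(\gamma)$. ∎

**Proposition 2.3.** *For every $q$-configuration $\sigma$ there are $q$-configurations $\sigma^0\equiv q,\sigma^1,\dots,\sigma^n=\sigma$ and contours $\gamma_1,\dots,\gamma_n$ with $v(\gamma_1)\ge\dots\ge v(\gamma_n)$ such that, for each $i$:*

1. *$D(\sigma^i)=D(\sigma^{i-1})\sqcup D(\gamma_i)$, and $O(\gamma_i)$ contains no defect of $\sigma^{i-1}$;*
2. *on $O(\gamma_i)$, the configuration $\sigma^{i-1}$ equals the type of $\gamma_i$, and $\sigma^i=\gamma_i$;*
3. *$\sigma^i=\sigma^{i-1}$ outside $V(\gamma_i)$.*

*Proof.* We erase the contours one at a time, smallest first.

If $d\ge2$, let $C$ be a smallest cluster and $R$ its bounding box. All other defects are at distance more than $M|C|^3$ from $C$. By (2.2), the connected shell $B(R,2)\setminus R$ contains no defect, so $\sigma$ takes a constant value $q'\in Q$ on it. If $d=1$, let $R$ be a shortest erasable interval, $C$ the set of defects in it, and $q'$ the spin on its two sides.

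Let $\gamma$ equal $\sigma$ on $R$ and $q'$ elsewhere. Let $\sigma'$ equal $q'$ on $R$ and $\sigma$ elsewhere. Then $D(\gamma)=C$ and $D(\sigma')=D(\sigma)\setminus C$. The halo of $\gamma$ is connected and contains no defect of $\sigma'$, so $\sigma'=q'$ on it. This gives the three properties for the pair $\sigma',\sigma$.

For $d\ge2$, $\gamma$ is a contour and the other clusters are unchanged, so we can iterate.

For $d=1$, a proper subinterval of $R$ that is erasable for $\gamma$ would be erasable for $\sigma$. Hence $\gamma$ is a contour. An interval that is erasable for $\sigma'$ and shorter than $R$ would lie at distance more than $\rho(\gamma)$ from $R$, so it too would be erasable for $\sigma$. The erased intervals therefore have non-decreasing lengths. ∎

We break ties by a fixed rule and call $\gamma_1,\dots,\gamma_n$ the contours of $\sigma$. They are *separated*, in the sense that

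$$\mathrm{dist}(D(\gamma_i),D(\gamma_j))>\min(\rho(\gamma_i),\rho(\gamma_j))\quad\text{for }i\neq j.$$

### 2.2 Entropy of contours

**Lemma 2.4.** *There is $A=A(d,|S|,M)$ such that $\rho(\gamma)\le e^{A\mathcal E(\gamma)}$ for every contour, and*

$$\sum_\gamma e^{-A\mathcal E(\gamma)}\le1,$$

*where the sum runs over the contours of a given type, up to translation.*

*Proof.* Let $k=|D(\gamma)|$. We first show that $D(\gamma)$ has a spanning tree whose edge vectors satisfy

$$\sum_{i=1}^{k-1}\log|u_i|\le A_1\mathcal E(\gamma),\qquad A_1=A_1(M).\tag{2.3}$$

*Case $d\ge2$.* Each merge of classes of sizes $a\le b$ supplies an edge of length at most $Ma^3$. Since $2\sqrt{a+b}\le\sqrt a+2\sqrt b$, induction shows that the sum of $\sqrt a$ over all merges is at most $2(k-\sqrt k)$. As $\log a\le\sqrt a$, the left side of (2.3) is at most $k(\log M+6)$. Now use (2.1).

*Case $d=1$.* The edges are the gaps between consecutive defects. Merge across the gaps in non-decreasing order of length, identifying each class with its convex hull.

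For a class $L$, let $E(L)$ be the sum of $J(x-y)\mathbf 1_{\{\gamma_x\ne\gamma_y\}}$ over pairs $x<L<y$ such that the only defects in $[x,y]$ are those of $L$. Such a pair determines $L$, so $\sum_LE(L)\le\mathcal E(\gamma)$.

Suppose that $L$ and $L'$, with $|L|\le|L'|$, merge into $P$ across a gap $g$. The gap on the other side of $L$ is at least $g$, possibly infinite. If $g>M|L|^{3/2}$, the spins on the two sides of $L$ differ, because $L$ is not erasable. Since $s\le2$, we then have

$$E(L)\ge\sum_{t=|L|+1}^{g}\frac{t-1}{(2t)^2}\ge\frac18\log\frac g{2|L|}.$$

So in all cases $\log g\le\frac32\log|L|+b$, where $b=\log M+8E(L)$. As $|P|\le3\max(|L'|,g)$, we also have

$$\log|P|\le\log3+\log|L'|+\tfrac12\log|L|+b.$$

Let $Y(P)$ be $3\log|P|$ plus the sum of the logarithms of the gaps inside $P$. The last two inequalities give

$$Y(P)\le Y(L)+Y(L')+4b+3\log3.$$

Since $Y$ vanishes on singletons, summing over the $k-1$ merges proves (2.3).

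The bound on $\rho$ follows from (2.1) and (2.3). Up to translation, a contour with $k$ defects is determined by a rooted plane tree with $k$ vertices (at most $4^k$ choices), its edge vectors, and the spins at the defects. If $A\ge(d+1)A_1+A_2$, then

$$e^{-A\mathcal E(\gamma)}\le e^{-A_2k}\prod_i|u_i|^{-d-1}.$$

With $\zeta=\sum_{u\ne0}|u|^{-d-1}$, the sum is at most $\sum_{k\ge1}(4\zeta|S|e^{-A_2})^k$. This is at most $1$ for large $A_2$. ∎

### 2.3 Stable sets and dilution

Following [MS], we call a set $W$ *stable* for a family of contours if it contains all their halos.

**Lemma 2.5.** *Let $M$ be large enough. Let $W$ be stable for a separated family of contours, and let $N$ be the union of their bodies. Then*

$$|N|\le\delta|W|\qquad\text{and}\qquad J(N,W^c)\le\delta F(W).\tag{2.4}$$

*Proof.* Let $N_j$ be the union of the bodies of the contours with $2^j\le v<2^{j+1}$, and put $R_j=M2^{3j/2}$. Their defect sets are at distance more than $R_j$ from each other and from $W^c$. By Lemma 2.2, each body lies within $R_j/8$ of its defect set.

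Hence the balls $B(x,R_j/4)$, $x\in N_j$, lie in $W$, and balls coming from different contours are disjoint. Each site is in at most $2^{j+1}$ of them, and each has at least $(R_j/4)^d$ sites.

Let $\phi$ be either the constant $1$ or $\phi(x)=\sum_{z\notin W}|x-z|^{-s}$. In both cases $\phi(x)\le2^s\phi(y)$ for $x\in N_j$ and $y\in B(x,R_j/4)$. Averaging over the balls gives

$$\sum_{x\in N_j}\phi(x)\le2^s\,2^{j+1}(4/R_j)^d\sum_{y\in W}\phi(y).$$

The sum of these coefficients over $j$ is $O(M^{-d})$.

It remains to treat $J_1$. Following a fixed path of length $|u|$ from $0$ to $u$ shows that

$$|\{x\in W:x+u\notin W\}|\le|u|F(W).\tag{2.5}$$

Since $\mathrm{dist}(N,W^c)>M/2$, the contribution of $J_1$ is at most $F(W)\sum_{|u|>M/2}|u|J_1(u)$. This coefficient also tends to $0$ as $M\to\infty$. ∎

**Definition 2.6.** For $W$ finite, a configuration $\eta\in S^W$ is *$q$-dilute* if $N=\{x\in W:\eta_x\ne q\}$ satisfies (2.4). For a contour $\gamma$ of type $q$ and $q'\in Q\setminus\{q\}$, let

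$$W_{q'}=\{x\notin D(\gamma):\gamma_x=q'\}.$$

These sets partition $V(\gamma)\setminus D(\gamma)$. A *decoration* of $\gamma$ is a configuration on $V(\gamma)$ that equals $\gamma$ on $V(\gamma)\cap D(\gamma)$ and is $q'$-dilute on each $W_{q'}$.

We have $F(W_{q'})\le F(\{\gamma=q'\})+\|J\|\,|D(\gamma)|$. With (2.1), this gives

$$F(V(\gamma))\le\mathcal E(\gamma),\qquad\sum_{q'\ne q}F(W_{q'})\le C_0\mathcal E(\gamma).\tag{2.6}$$

Consider contours $\gamma_j,\gamma_i$ of $\sigma$ with $j<i$. The halo $O(\gamma_i)$ is connected and contains no defect of $\gamma_j$, so $\gamma_j$ is constant on it. Therefore

$$O(\gamma_i)\text{ is disjoint from }V(\gamma_j),\text{ or contained in one of the sets }W_{q'}\text{ of }\gamma_j.\tag{2.7}$$

We call $\gamma_i$ *outer* if the first alternative holds for all $j<i$.

**Proposition 2.7.** *Let $M$ be large enough. The outer contours of a $q$-configuration $\sigma$ have type $q$. Their bodies are disjoint and cover $\{\sigma\ne q\}$. For each outer contour $\gamma$:*

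1. *the restriction of $\sigma$ to $V(\gamma)$ is a decoration of $\gamma$;*
2. *$J(V(\gamma),V')\le2\delta F(V(\gamma))$, where $V'$ is the union of the other outer bodies.*

*Proof.* By (2.7) and induction, every body is contained in an outer one. The first assertions follow, because $\sigma^i=q$ outside $V(\gamma_1)\cup\dots\cup V(\gamma_i)$.

Let $\gamma=\gamma_j$ be outer and write $V=V(\gamma)$. We have $\sigma^j=\gamma$ on $V$. By (2.7), any later contour that changes a spin in $V$ has its halo in some $W_{q'}$. Lemma 2.5 applied to each $W_{q'}$ gives Item 1.

The set $V^c$ is stable for the outer contours that come after $\gamma$. By Lemma 2.5, they contribute at most $\delta F(V)$ to Item 2.

The bodies of the earlier contours avoid $O(\gamma)$, so they lie at distance more than $\rho(\gamma)/2$ from $V$. Write $v=v(\gamma)$. Through the kernel $|u|^{-s}$, they contribute at most

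$$C|V|\rho(\gamma)^{d-s}\le CM^{d-s}|V|v^{d-s},\qquad C=C(d,s).$$

For $x\in V$, the ball $B(x,v)$ contains at least $v^d$ sites outside $V$, so $F(V)\ge|V|v^{d-s}$. The kernel $J_1$ is handled by (2.5) as before. The earlier contours thus contribute at most $\delta F(V)$ when $M$ is large. ∎

From now on, $M$ is fixed so that Lemma 2.5 and Proposition 2.7 hold.

## 3. Free energies and the Peierls estimate

### 3.1 A constrained variational principle

For a translation invariant measure $\mu$, let $\mathrm{Ent}_W(\mu)$ be the entropy of its marginal on a finite set $W$, and let $\mathrm{ent}(\mu)$ be its entropy per site. The chain rule in lexicographic order gives

$$\mathrm{Ent}_W(\mu)\ge|W|\,\mathrm{ent}(\mu)\quad\text{for every finite }W.\tag{3.1}$$

Define

$$\varepsilon_0=(e-h)(\sigma_0)+\sum_{X\ni0}\frac{\Phi_X}{|X|},\qquad\mathcal P(\mu)=\mathrm{ent}(\mu)-\beta\mu(\varepsilon_0).$$

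By (A1), the interaction is absolutely summable. Hence $\mathcal P$ is upper semicontinuous, and its maximisers are exactly the translation invariant Gibbs measures [G, Chapter 15]. For $q\in Q$, let

$$p_q=\max\{\mathcal P(\mu):\mu\text{ translation invariant},\ \mu(\sigma_0\ne q)\le\delta\},\qquad p^*=\max_{q\in Q}p_q.$$

We call $q$ *dominant* if $p_q=p^*$. The constant configuration shows that $p_q\ge\beta h_q$. Since $h_m=0$,

$$\beta h(a)\le p^*\quad\text{for all }a\in S.\tag{3.2}$$

For $\eta\in S^W$, let $\eta^q$ be its extension by $q$, and put

$$H^q_W(\eta)=U(\eta^q)+\sum_{x\in W}(e-h)(\eta_x).$$

Let $Z_q(W)$ be the sum of $e^{-\beta H^q_W(\eta)}$ over all $\eta$. Let $Z^{\rm dil}_q(W)$ be the same sum restricted to $q$-dilute $\eta$.

**Proposition 3.1.** *For every $q\in Q$ and every finite set $W$,*

$$\log Z_q(W)\ge p_q|W|-4\beta K\delta F(W),$$

$$\log Z^{\rm dil}_q(W)\le p_q|W|+8\beta K\delta F(W).$$

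*Proof.* Let $\mu$ attain $p_q$, and write $F=F(W)$. Say that $X$ *crosses* $W$ if it meets both $W$ and $W^c$. In that case $|X|\le2|X\cap W|\,|X\setminus W|$, so (A1) gives

$$\sum_{X\text{ crosses }W}|X|\,\|\Phi_X\|_\infty\le2KF.\tag{3.3}$$

Let $H^\circ_W=\sum_{X\subset W}\Phi_X+\sum_{x\in W}(e-h)(\sigma_x)$. The term $\Phi_X$ vanishes unless some spin in $X$ differs from $q$, and this has $\mu$-probability at most $\delta|X|$. By (3.3),

$$\big|\mu(H^\circ_W)-|W|\mu(\varepsilon_0)\big|\le2K\delta F,\qquad\big|\mu(H^\circ_W)-\mu(H^q_W)\big|\le2K\delta F.\tag{3.4}$$

Jensen's inequality gives $\log Z_q(W)\ge\mathrm{Ent}_W(\mu)-\beta\mu(H^q_W)$. Together with (3.1) and (3.4), this proves the first bound.

For the second, let $\nu$ be the law proportional to $e^{-\beta H^q_W}$ on $q$-dilute configurations. Then

$$\log Z_q^{\rm dil}(W)=\mathrm{Ent}(\nu)-\beta\nu(H^q_W).$$

Choose $L$ so that the translates of $W$ by $L\mathbb Z^d$ are disjoint. Take a sample of $\mu$ and replace its spins on each translate by an independent sample of $\nu$. Call the resulting periodic law $\tilde\mu$, and let $\bar\mu$ be the average of its $L^d$ translates.

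The first inequality in (2.4) gives $\bar\mu(\sigma_0\ne q)\le\delta$. Hence $\mathcal P(\bar\mu)\le\mathcal P(\mu)$.

By independence, (3.1) and concavity of entropy,

$$L^d\big(\mathrm{ent}(\bar\mu)-\mathrm{ent}(\mu)\big)\ge\mathrm{Ent}(\nu)-|W|\,\mathrm{ent}(\mu).$$

The change of energy per period is

$$L^d\big(\bar\mu(\varepsilon_0)-\mu(\varepsilon_0)\big)=\nu(H^\circ_W)-\mu(H^\circ_W)+{\sum}'\big(\tilde\mu(\Phi_X)-\mu(\Phi_X)\big).$$

Here $\sum'$ runs over the sets $X$, modulo $L\mathbb Z^d$, that cross some translate of $W$.

By (3.3), the terms $\mu(\Phi_X)$ contribute at most $2K\delta F$. For the others, use

$$|\tilde\mu(\Phi_X)|\le\|\Phi_X\|_\infty\sum_{x\in X}\tilde\mu(\sigma_x\ne q).$$

The sites $x$ outside the translates contribute at most $2K\delta F$. A site inside a translate can be moved into $W$, and $X$ then crosses $W$. So these sites contribute at most $K\nu(J(N,W^c))\le K\delta F$, by the second inequality in (2.4). That inequality also gives $|\nu(H^\circ_W)-\nu(H^q_W)|\le K\delta F$.

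Using (3.4) once more, we obtain

$$0\ge L^d\big(\mathcal P(\bar\mu)-\mathcal P(\mu)\big)\ge\mathrm{Ent}(\nu)-\beta\nu(H^q_W)-p_q|W|-8\beta K\delta F.\qquad∎$$

**Remark.** The second bound holds whether or not $q$ is dominant. In the classical theory, its counterpart is proved by induction on the volume.

### 3.2 The Peierls estimate

Put $w(\gamma)=\exp(-\beta\mathcal E(\gamma)/(2K))$.

**Proposition 3.2.** *Let $q$ be dominant and let $\Lambda$ be a box. For any distinct contours $\gamma^1,\dots,\gamma^n$ of type $q$,*

$$\mu^q_\Lambda\big(\gamma^1,\dots,\gamma^n\text{ are outer contours}\big)\le\prod_{i=1}^nw(\gamma^i).$$

*Proof.* We proceed in three steps.

**Step 1.** *For a contour $\gamma$ of type $q$ with body $V$,*

$$\sum_{\eta\text{ decoration of }\gamma}e^{-\beta H^q_V(\eta)}\le\exp\Big(p^*|V|-\frac\beta K\mathcal E(\gamma)+11\beta K\delta C_0\mathcal E(\gamma)\Big).$$

Let $\eta$ be a decoration and $N_{q'}=\{x\in W_{q'}:\eta_x\ne q'\}$. Let $\eta^{(q')}$ equal $\eta$ on $W_{q'}$ and $q'$ elsewhere. Consider

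$$\Phi_X(\eta^q)-\Phi_X(\gamma)-\sum_{q'\ne q}\Phi_X(\eta^{(q')}).$$

This vanishes if $X$ lies in one $W_{q'}$, or if $X$ meets no $N_{q'}$. Otherwise its absolute value is at most $3n_X\|\Phi_X\|_\infty$, where $n_X$ counts the sets $N_{q'}$ met by $X$. Moreover, $X$ crosses each of the corresponding $W_{q'}$.

Sum over $X$ and apply (A1), (2.4) and (A2). This gives

$$H^q_V(\eta)\ge\frac{\mathcal E(\gamma)}K-\sum_{x\in V\cap D(\gamma)}h(\gamma_x)+\sum_{q'\ne q}\Big(H^{q'}_{W_{q'}}(\eta)-3K\delta F(W_{q'})\Big).$$

The sum over decorations now factorises over the sets $W_{q'}$. The claim follows from Proposition 3.1, (3.2) and (2.6).

**Step 2.** *Suppose that $V\subset\Lambda$. Condition on the spins outside $V$, and suppose that $N=\{x\notin V:\sigma_x\ne q\}$ satisfies $J(V,N)\le2\delta F(V)$. Then $\sigma$ decorates $\gamma$ with conditional probability at most $w(\gamma)$.*

Up to an additive constant, the conditional Hamiltonian differs from $H^q_V$ only through the sets $X$ that meet both $V$ and $N$. The difference is at most $3KJ(V,N)\le6K\delta F(V)$ in absolute value.

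The conditional probability is therefore at most $e^{12\beta K\delta F(V)}/Z_q(V)$ times the sum in Step 1. Since $p_q=p^*$, Proposition 3.1 and (2.6) bound it by

$$\exp\Big(-\frac\beta K\mathcal E(\gamma)+27\beta K\delta C_0\mathcal E(\gamma)\Big).$$

This is at most $w(\gamma)$ by the choice of $\delta$.

**Step 3.** *Conclusion.* We may assume that the event in the proposition is not empty. The bodies $V_i=V(\gamma^i)$ are then disjoint. The sites of $V_i\cap D(\gamma^i)$ lie in $\Lambda$, since $\sigma\ne q$ there. Hence $V_i\subset\Lambda$ by Lemma 2.2.

Let $\mathcal A_i$ be the event that $\sigma$ decorates $\gamma^i$. It depends only on the spins in $V_i$. Let $\mathcal B$ be the event that, for every $i$,

$$J\Big(V_i,\big(\{\sigma\ne q\}\cup V_1\cup\dots\cup V_n\big)\setminus V_i\Big)\le2\delta F(V_i).$$

It depends only on the spins outside all the $V_i$.

By Proposition 2.7, our event is contained in $\mathcal B\cap\mathcal A_1\cap\dots\cap\mathcal A_n$. Apply Step 2 to $V_1,\dots,V_n$ in turn. ∎

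## 4. Connection with the phase diagram

It remains to show that each dominant label gives one phase, and that there are no others. For the first point, we exchange spins between two independent samples, as in van den Berg's disagreement argument [B]. The long bonds are handled by a random cluster representation in the manner of [ES, BG]. The second point follows from a standard convexity argument; see [I].

### 4.1 Two replicas

Define

$$T(u)=2\sum_{\gamma:\ 0,u\in V(\gamma)}w(\gamma),\qquad\tilde J=\mathbf 1_{\{0\}}+4\beta KJ,\qquad G=\sum_{n\ge0}T*(\tilde J*T)^{*n},$$

where $\gamma$ runs over the contours of a given type. These functions do not depend on the type, nor on $\Phi,e,h$.

The norm $\|\phi\|_*=\sum_u|\phi(u)|+\sup_u(1+|u|)^s|\phi(u)|$ satisfies $\|\phi*\psi\|_*\le2^s\|\phi\|_*\|\psi\|_*$. By Lemmas 2.2 and 2.4, and since $\mathcal E(\gamma)\ge1$, we have for large $\beta$

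$$\|T\|_*\le e^{-\beta/(4K)}.\tag{4.1}$$

As $\sum_u\tilde J(u)=O(\beta)$, the function $G$ is summable for large $\beta$. If $J_1=0$, then also $\|\tilde J\|_*=O(\beta)$, so $\|G\|_*\le1$ for large $\beta$. We assume from now on that $\beta$ is this large.

**Proposition 4.1.** *Let $q$ be dominant, and let $\Lambda\subset\Lambda'$ be boxes. If $f$ and $g$ depend on the spins in finite sets $A$ and $B$, then*

$$|\mu^q_\Lambda(f)-\mu^q_{\Lambda'}(f)|\le2\|f\|_\infty\sum_{x\in A,\,y\notin\Lambda}G(x-y),\tag{4.2}$$

$$|\mathrm{Cov}_{\mu^q_\Lambda}(f,g)|\le2\|f\|_\infty\|g\|_\infty\sum_{x\in A,\,y\in B}G(x-y).\tag{4.3}$$

*Proof.* Sample $\sigma$ from $\mu^q_\Lambda$ and $\sigma'$ from $\mu^q_{\Lambda'}$ independently, and let $\Delta=\{x:\sigma_x\ne\sigma'_x\}$. Put

$$b_X=2\|\Phi_X\|_\infty-\Phi_X(\sigma)-\Phi_X(\sigma')\ge0.$$

Given $\sigma,\sigma'$, declare each $X$ with $|X\cap\Delta|\ge2$ *open* with probability $1-e^{-\beta b_X}\le4\beta\|\Phi_X\|_\infty$, independently. Only finitely many sets are open. Link two sites of $\Delta$ if they belong to a common open set. Write $x\leftrightarrow y$ if $x,y\in\Delta$ lie in the same component.

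Apart from on-site factors, the joint weight of $\sigma$, $\sigma'$ and the open sets is

$$\prod_{|X\cap\Delta|\le1}e^{-\beta(\Phi_X(\sigma)+\Phi_X(\sigma'))}\prod_{|X\cap\Delta|\ge2}e^{-2\beta\|\Phi_X\|_\infty}\prod_{X\text{ open}}\big(e^{\beta b_X}-1\big).$$

Let $\mathcal K$ be the union of the components that meet $A$. If $\mathcal K\subset\Lambda$, exchanging $\sigma$ and $\sigma'$ on $\mathcal K$ preserves $\Delta$ and the weight. Indeed, for each $X$ in the first or third product, the exchange affects all of $X\cap\Delta$ or none of it. This involution exchanges $f(\sigma)$ and $f(\sigma')$, so

$$|\mu^q_\Lambda(f)-\mu^q_{\Lambda'}(f)|\le2\|f\|_\infty\mathbf P(\mathcal K\not\subset\Lambda).$$

When $\Lambda=\Lambda'$, the covariance is half the mean of $(f(\sigma)-f(\sigma'))(g(\sigma)-g(\sigma'))$. The involution changes the sign of this product if $\mathcal K\cap B=\emptyset$. Both claims will therefore follow from

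$$\mathbf P(x\leftrightarrow y)\le G(x-y).$$

Every site of $\Delta$ lies in the body of an outer contour of $\sigma$ or of $\sigma'$. Mark each such contour with its replica. If $x\leftrightarrow y$, there is a sequence of marked contours whose first body contains $x$, whose last body contains $y$, and whose consecutive bodies either intersect or are both met by an open set.

Take a shortest such sequence, and use open sets only between disjoint bodies. The marked contours are then distinct, and so are the open sets.

By Proposition 3.2 and the independence of the replicas, the contours cost at most the product of their weights $w$. Given the replicas, (A1) bounds the cost of each step from a body $V$ to the next body $V'$ by $\sum_{z\in V,\,z'\in V'}\tilde J(z-z')$. Summing over sequences of $n+1$ marked contours gives at most $T*(\tilde J*T)^{*n}(x-y)$. ∎

### 4.2 Proof of Theorem 1.1

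We apply everything above with $2K$ in place of $K$. This leaves room to perturb the interaction in Step 3.

**Step 1.** *The map $\Theta$.* Define

$$\Theta_q(h)=\frac{p_q(h)-p_m(h)}\beta.$$

Then $Q(h)$ is the set of dominant labels.

If $\mu(\sigma_0\ne q)\le\delta$, the function $h\mapsto\mu(h(\sigma_0))-h_q$ is $2\delta$-Lipschitz for the sup norm. Taking the maximum over $\mu$, so is $p_q(h)/\beta-h_q$. Thus $\Theta-\mathrm{id}$ is $4\delta$-Lipschitz, with $4\delta<1$. By the contraction principle, $\Theta$ is a bi-Lipschitz bijection of $\mathcal H$.

**Step 2.** *Items 1 and 3.* Let $q$ be dominant. By (4.2), the measures $\mu^q_\Lambda$ converge to a Gibbs measure $\mu^q$. The limit does not depend on the sequence of boxes, so it is translation invariant.

Inequality (4.3) passes to the limit and gives Item 3. Since $G$ is summable, it also shows that tail events are independent of local functions. Hence $\mu^q$ is tail trivial, and so extremal [G, Theorem 7.7].

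By Propositions 2.7 and 3.2,

$$\kappa:=\mu^q(\sigma_0\ne q)\le T(0),$$

which is exponentially small in $\beta$ by (4.1).

Since $\mu^q$ maximises $\mathcal P$, we have $\mathcal P(\mu^q)\ge\beta\max h$. Applying (A2) to a single changed spin gives $e\ge-K\|J\|$. The interaction term in $\mu^q(\varepsilon_0)$ has absolute value at most $\kappa K\|J\|$. Therefore

$$(1-\kappa)(\max h-h_q)\le\beta^{-1}\mathrm{Ent}_{\{0\}}(\mu^q)+2\kappa K\|J\|.$$

The right side is exponentially small in $\beta$, which completes Item 1.

**Step 3.** *Item 2.* Let $\mu$ be a translation invariant Gibbs measure, and let $f$ be a local function. Subtract from the Hamiltonian $t$ times the sum of the translates of $f$, where $t>0$, and put the result in normal form.

The added many-body terms have finite range and vanish on constant configurations. On any $q$-configuration $\sigma$, their sum is at most $C_ft\,\mathcal E(\sigma)$ in absolute value, for a constant $C_f$. The on-site terms change $e$ and $h$ by $O(t)$. Since $J(u)>0$ for all $u\ne0$, the perturbed model satisfies (A1) and (A2) with constant $2K$ when $t$ is small.

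Choose $t_n\downarrow0$ so that the same label $q$ is dominant for every $t_n$, and let $\mu^q_{t_n}$ be the corresponding phases. The constrained free energies are continuous in $t$, so $q$ is dominant at $t=0$. Finite volume expectations are continuous in $t$, and (4.2) is uniform in $t$. Hence

$$\mu^q_{t_n}(f)\longrightarrow\mu^q(f).$$

The variational principle for the two models gives

$$\mathcal P(\mu)\ge\mathcal P(\mu^q_{t_n}),\qquad\mathcal P(\mu^q_{t_n})+\beta t_n\mu^q_{t_n}(f)\ge\mathcal P(\mu)+\beta t_n\mu(f).$$

Adding these yields $\mu(f)\le\mu^q_{t_n}(f)$. Letting $n\to\infty$, we obtain

$$\mu(f)\le\max_{q\in Q(h)}\mu^q(f)\quad\text{for every local }f.$$

By the Hahn–Banach theorem, $\mu$ lies in the convex hull of the $\mu^q$, $q\in Q(h)$.

If $\mu$ is only periodic, apply this to the average of its translates. By uniqueness of the extremal decomposition [G, Theorem 7.26], the decomposition of $\mu$ itself is carried by the same measures. ∎

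### 4.3 Proof of Corollary 1.2

For Item 1, put both interactions in normal form. The on-site part of $\Psi$ changes $e$ by a small amount and shifts the origin of $\mathcal H$. Take $s=d+2$ and $J_1(u)=\sum_{X\ni0,u}\|\Psi_X\|_\infty$. Then (A1) holds, and $\sum_u|u|J_1(u)$ is small.

Following a path from $0$ to $u$ gives

$$|\{x:\sigma_x\ne\sigma_{x+u}\}|\le|u|\,|D(\sigma)|.$$

Hence $\mathcal E(\sigma)\le C|D(\sigma)|$, and the perturbation changes the left side of (A2) by a small multiple of $|D(\sigma)|$. The usual Peierls condition bounds the unperturbed left side below by a fixed positive multiple of $|D(\sigma)|$. This proves (A2).

For Item 2, take $J_1=0$, so that (A1) is clear. The pairs in $\mathcal E(\sigma)$ with both spins in $Q$ are controlled by $U(\sigma)$. The remaining terms add up to at most $(1+2\|J\|)\,|\{x:\sigma_x\notin Q\}|$, which is controlled by $\sum_xe(\sigma_x)$. This proves (A2). ∎

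## 5. Questions and possible extensions

Our method gives Lipschitz coexistence surfaces. It does not give the complex analytic information that a cluster expansion provides. Is the free energy analytic in $h$ wherever a single phase is dominant, for every $s>d$?

The phases considered here are small perturbations of ground states. The variational definition of $p_q$ also makes sense for phases favoured by entropy, as in [BKL]. Can the argument show that the Potts model with many colours has a first order transition for every $s>d\ge2$?

Finally, (A2) fails when a repulsive tail with $s\le d+1$ competes with a short range attraction. Modulated patterns are then expected to replace the constant ground states. Such patterns have soft deformations, and it is not clear to us what should play the role of a defect in the merging procedure.
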